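# Maximal curves of genus at least $\frac32q^{5/3}$ are quotients of the Hermitian curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every characteristic, that an $\mathbb F_{q^2}$-maximal curve of genus $g\ge\frac32q^{5/3}$ is a Galois quotient of the Hermitian curve. The exponent $5/3$ is best possible. For $q\ge109$ we list all maximal curves with $g>(q+1)^2/8+1$. In particular, for these $q$ the curve of third largest genus is unique.

## 1. Introduction

Let $k=\mathbb F_{q^2}$, of characteristic $p$. A smooth, projective, geometrically irreducible curve $X/k$ of genus $g$ is *maximal* if $\#X(k)=q^2+1+2gq$. Examples are the Hermitian curve $\mathcal H:y^q+y=x^{q+1}$ and its quotients by subgroups of $\operatorname{Aut}\mathcal H=\mathrm{PGU}_3(q)$.

### Previous results

- One has $g\le q(q-1)/2$ (Ihara [I]), with equality only for $\mathcal H$ (Rück–Stichtenoth [RS]). Otherwise $g\le (q-1)^2/4$ [FT].
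- Fuhrmann, Garcia and Torres [FGT] characterized the curves $y^q+y=x^m$, $m\mid q+1$, by a condition on non-gaps. They deduced that the curve of genus $(q-1)^2/4$ is unique. For even $q$ see [AT, KT2].
- Korchmáros and Torres [KT2] showed that the third largest genus is $g_3=\lfloor(q^2-q+4)/6\rfloor$. Beelen, Montanucci and Niemann [BMN] recently proved uniqueness in genus $g_3$ for $p=3$. For $p\ne3$ it was open apart from small $q$.
- Tafazolian [T] proved that for $q\ge7$ and $p\ne3$ the only possible genus strictly between $\lfloor(q^2-2q+5)/8\rfloor$ and $(q^2-2q+3)/6$ is $(q-1)(q-2)/6$. This leaves $q/6+O(1)$ larger values undecided. He also described the curves of Frobenius dimension at least $4$ whose genus exceeds the corresponding Halphen number.
- For $q=\ell^3$ with $\ell>2$, Giulietti and Korchmáros [GK] constructed a maximal curve of genus $\frac12(q^{5/3}-2q+q^{2/3})$ that is not covered by $\mathcal H$.

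### New results

**Theorem A.** *Every maximal curve over $k$ of genus $g\ge\frac32q^{5/3}$ is $k$-isomorphic to $\mathcal H/G$ for some $G\le \mathrm{PGU}_3(q)$.*

By [GK], the exponent cannot be lowered, and $\frac32$ cannot be replaced by a constant below $\frac12$. We do not claim that $\frac32$ is optimal, and the theorem is empty for small $q$. Plane equations for all quotients $\mathcal H/G$ are given in [MW].

Theorem A follows from a statement about the natural embedding of $X$, which is recalled in §2.

**Theorem B.** *Suppose that the naturally embedded maximal curve $X$ lies on an irreducible surface of degree $d$ over $\bar k$, with $q\ge4d^3$ and $g\ge d^2(q+1)$. Then $X$ is $k$-isomorphic to $\mathcal H/G$ with $|G|\le d$.*

**Corollary C.** *Let $q\ge109$. The genera $g>(q+1)^2/8+1$ of maximal curves over $k$ are exactly $q(q-1)/2$, $\lfloor(q-1)^2/4\rfloor$, and the following.*

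| $q \bmod 3$ | further genera |
|---|---|
| $0$ | $q(q-1)/6,\quad q(q-3)/6$ |
| $1$ | $q(q-1)/6$ |
| $2$ | $(q^2-q+4)/6,\quad (q^2-q-2)/6,\quad (q-1)(q-2)/6$ |

*Each is attained by exactly one maximal curve up to $k$-isomorphism.*

**Corollary D.** *The limit points of $g/q^2$ for maximal curves, as $q\to\infty$, are exactly $0$ and the numbers $1/(2m)$ with $m$ a positive integer.*

### Method

A curve of large genus lies on a surface of small degree (§3). A height estimate shows that a two-parameter family of hyperplane sections of this surface consists of rational curves (§4). The general member meets $X$ in a copy of $\mathbb P^1(\mathbb F_q)$ (§5). The members through a generic point then sweep out a cover of $X$, which we identify with $\mathcal H$ (§6). A point count shows that the cover is Galois (§7).

Quadrics, cubics and surfaces of minimal degree were used earlier in [KT2, BMN, T]. The use of all curves through one point is inspired by Mori's characterization of projective space [M]. The final count adapts arguments of [I], [RS] and [FGT, Lemma 2.2].

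## 2. Conventions and quoted facts

Put $n=q+1$. Points may have coordinates in any algebraically closed extension of $\bar k$. A point is *constant* if it is defined over $\bar k$. A point of a $\bar k$-variety is *generic* if it lies on no proper closed $\bar k$-subvariety.

Let $F$ raise coordinates to the $q$-th power. Write $a\cdot b=\sum a_ib_i$, and let $H_a$ be the hyperplane $\{b:a\cdot b=0\}$. If $a$ is a generic point of a variety spanning $\mathbb P^r$, then $H_a$ contains no constant point.

We use the following facts.

**(F1)** [FGT, Lemma 1.1, Proposition 1.5(iv)]. The $k$-Frobenius acts as $-q$ on the Jacobian of a maximal curve. Both $q$ and $q+1$ are non-gaps at each rational point.

**(F2)** (Natural embedding [KT1, Theorem 3.2 and proof of Lemma 4.1].) The curve $X$ embeds over $k$ as a smooth curve of degree $n$ spanning some $\mathbb P^r$ and lying on $\sum x_i^{q+1}=0$. For every $P\in X$,
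$$H_{FP}\cdot X=qP+F^2P.\tag{1}$$
If $r=2$ then $X\cong\mathcal H$, so we assume $r\ge3$ throughout.

**(F3)** (Kneser [K].) Let $A$ be a nonempty subset of a finite abelian group, and let $N$ be the stabilizer of the $j$-fold sumset $jA$. Then $|jA|\ge j|A+N|-(j-1)|N|$.

**(F4)** (Lang–Steinberg [St].) Over an algebraically closed field of characteristic $p$, a form $\sum a_{ij}X_iX_j^q$ with $\det(a_{ij})\ne0$ is linearly equivalent to $\sum X_i^{q+1}$.

In the function field of a curve over an algebraically closed field, put $|a|_\nu=\exp(-\operatorname{ord}_\nu a)$ and
$$h(a_0:\dots:a_m)=\sum_\nu\log\max_i|a_i|_\nu .$$
Thus $h(u):=h(1:u)$ is the degree of $u$. Norms of vectors and polynomials are maximum norms. The height of a polynomial is that of its coefficient vector. By Gauss's lemma, it bounds the height of each root in the field.

## 3. A surface of small degree

Fix $P_0\in X(k)$. By (1), $L=nP_0$ is a hyperplane section. Let $A_m\subset\mathbb Z/n$ be the set of residues of the non-gaps at $P_0$ that are at most $mn$. By (F1),
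$$|A_m|=h^0(mL)-h^0((m-1)L),\qquad g=\sum_{m\ge1}(n-|A_m|).$$
Also $A_i+A_j\subset A_{i+j}$ and $\{0,-1\}\subset A_1$. In particular, $|A_m|$ increases strictly until it reaches $n$.

The first lemma is a weak form of Halphen's classical bound.

**Lemma 3.1.** *If $X$ lies on an irreducible surface of degree $d\ge2$, then*
$$2g\le n^2/d+n(d-4)+d^4/4.$$

*Proof.* A general hyperplane cuts $X$ in a set $\Gamma$ of $n$ points, lying on an integral curve $C$ of degree $d$. The number $|A_m|$ is at least the number of conditions that $\Gamma$ imposes on forms of degree $m$.

For $m\le m_0=\lfloor q/d\rfloor$, a form of degree $m$ through $\Gamma$ contains $C$. Projecting $C$ birationally onto a plane curve of degree $d$ gives
$$|A_m|\ge dm-d(d-3)/2\qquad(m\le m_0).$$
The terms with $m\le m_0$ therefore contribute at most $(n+d(d-4)/2)^2/d$ to $2g$.

Moreover $n-|A_{m_0}|\le b:=\binom d2$, so the later terms contribute at most $b(b-1)$. Finally, $d(d-4)^2/4+b(b-1)\le d^4/4$. ∎

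**Lemma 3.2.** *If $g\ge\frac32q^{5/3}$, then $X$ lies on an irreducible surface of degree at most $q^{1/3}$.*

*Proof.* Put $t=q^{1/3}$, $s=\lfloor t\rfloor$ and $\tau=(s+3)/3$. Ihara's bound gives $t>3$. We claim that
$$h^0(sL)<\binom{s+3}3=\tau\sum_{m=0}^s(m+1).$$
If not, then $|A_m|\ge\tau(m+1)$ for some $1\le m\le s$.

Suppose that $j\ge1$ and $jA_m\ne\mathbb Z/n$, and let $N$ be the stabilizer of $jA_m$. The elements $0,-1,\dots,-m$ of $A_m$ lie in distinct cosets of $N$, since otherwise they would meet every coset. So $|N|\le|A_m+N|/(m+1)$, and (F3) gives $|jA_m|\ge\tau(jm+1)$.

Hence $|A_i|\ge\min(n,1+\tau m\lfloor i/m\rfloor)$ for all $i$, and
$$g\le m\sum_{j\ge0}\max(0,q-\tau mj)\le\frac{(q+\tau m/2)^2}{2\tau}\le\frac{3(t^3+t^2/3)^2}{2(t+2)}<\frac32t^5 .$$
This contradiction proves the claim. Thus

$(*)$ any four linear forms satisfy a nontrivial homogeneous relation of degree $s$ on $X$.

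We show by induction on $r\ge3$ that every irreducible curve in $\mathbb P^r$ of degree $n>s^3$ with property $(*)$ lies on an irreducible surface of degree at most $s$. This is clear for $r=3$.

Let $r>3$, and let $B$ be the common zero set of the forms of degree $s$ through the curve. By $(*)$ and general projection to $\mathbb P^3$, the set $B$ contains no threefold and no irreducible surface of degree greater than $s$.

Project from a general point and apply the induction hypothesis. The curve then lies on an irreducible three-dimensional cone of degree at most $s$. This cone is not contained in $B$, so the curve lies on an irreducible surface $S$ of degree at most $s^2$. Since $n>s^3$, Bézout's theorem gives $S\subset B$. Hence $\deg S\le s$. ∎

**Theorem B implies Theorem A.** Let $d\le t=q^{1/3}$ be the degree given by Lemma 3.2. If $d>t/2$, then Lemma 3.1 and $t>3$ give
$$2g\le 2n^2/t+nt+t^4/4<3t^5,$$
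a contradiction. So $q\ge8d^3$ and $d^2n\le t^2n/4\le g$, and Theorem B applies. ∎

## 4. A family of rational curves

In §§4–7, $X$ lies on an irreducible surface $S$ of degree $d\ge2$, with $q\ge4d^3$ and $g\ge d^2n$. Since $\#X(k)>2(q^2+1)$, the curve $X$ is not hyperelliptic.

General projections to $\mathbb P^3$ show two things. The surface $S$ is cut out set-theoretically by forms of degree $d$, and $\operatorname{Sing}S$ lies on a hypersurface of degree $d-1$ not containing $S$. As $n>d^2$, Bézout's theorem gives $F^2S=S$ and $X\not\subset\operatorname{Sing}S$.

Put $X'=FX$ and $S'=FS$. The map $F$ interchanges $(X,S)$ with $(X',S')$ and preserves the relation $x\cdot y=0$. So every statement below has a *dual*. Define the intersection cycles
$$C_y=S\cdot H_y,\qquad C'_x=S'\cdot H_x .$$
Let $\mathcal O$ and $\mathcal O'$ be the local rings of $S$ along $X$ and of $S'$ along $X'$. They are discrete valuation rings.

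Choose general linear forms $\xi_0,\xi_1,\xi_2$ over $\bar k$. They define a finite map $S\to\mathbb P^2$ whose restriction to $X$ is unramified. Put $t_j=\xi_j/\xi_0$. Let $S^\circ$ be the open set where $S$ is smooth, $\xi_0\ne0$ and $(t_1,t_2)$ is étale. It meets $X$.

Normalize the coordinate vector $x$ on $S^\circ$ by $\xi_0(x)=1$, and put $\partial_j=\partial/\partial t_j$. On $X$, the differentials $dt_1,dt_2$ are sections of $K_X+2L$ without common zero. Hence $u=dt_2/dt_1\in\bar k(X)$ satisfies
$$h(u)=2g-2+2n.\tag{2}$$

**Lemma 4.1.** *Let $A\subset S$ be an integral curve meeting $S^\circ$. On its normalization, the polar divisors of the vectors $x$ and $(\partial_1x,\partial_2x)$ have degree at most $\deg A$ and $(d-1)\deg A$, respectively.*

*Proof.* The first bound is clear. Fix $a\in A\cap S^\circ$, and let $z$ be a general linear combination of the entries of $x$. Then $(\partial_1z,\partial_2z)$ has the same polar divisor on $A$ as $(\partial_1x,\partial_2x)$. Also $z$ separates $a$ from the other points of its fibre over $\mathbb P^2$.

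So $(t_1,t_2,z)$ identifies a neighbourhood of $a$ with an open subset of a surface $G=0$ of degree $d$, and $G_z(a)\neq0$. Now use $(1:\partial_1z:\partial_2z)=(G_z:-G_{t_1}:-G_{t_2})$. ∎

**Lemma 4.2.** *Let $P$ be a generic point of $X$. Then $C_{FP}$ is an integral curve, and $H_{FP}$ is transversal to $S$ at $P$ and at $F^2P$.*

*Proof.* Transversality at $F^2P$ follows from (1). So exactly one component $A$ of $C_{FP}$ passes through $F^2P$, and it has multiplicity one. It cuts on $X$ a divisor $aP+F^2P\sim L+(a-q)P$.

Let $\tilde S\to S$ be a resolution that is an isomorphism over the smooth locus, and identify curves with their strict transforms. The Albanese variety of $\tilde S$ is generated by a general hyperplane section, because a curve of positive self-intersection cannot be contracted by a nonconstant morphism. Hence
$$\dim\operatorname{Pic}^0\tilde S\le\tbinom{d-1}2<g .$$
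The class of $A$ lies in a constant translate of $\operatorname{Pic}^0\tilde S$. So $(a-q)(P-P_0)$ lies in a constant translate of a proper abelian subvariety of the Jacobian of $X$. Since $P$ is generic, this forces $a=q$.

Any other component $A_1$ of $C_{FP}$ is therefore disjoint from $X$. It is not defined over $\bar k$, since $H_{FP}$ has no constant point. So its specializations cover $\tilde S$, and one of them meets $X$. That specialization has intersection number $0$ with $X$, so it contains $X$. This is impossible, as its degree is less than $n$. Thus $C_{FP}=A$.

Finally, suppose $H_{FP}\supset T_PS$. Since $P$ is generic, $\partial_jx\cdot Fx=0$ identically on $X$ for $j=1,2$. Put $\lambda=x\cdot F(x(P))$. For $Q\in X$ near $P$,
$$\partial_j\lambda(Q)=\partial_jx(Q)\cdot F\big(x(P)-x(Q)\big).$$
So $\lambda,\partial_1\lambda,\partial_2\lambda$ all vanish on the length-$q$ subscheme $qP$ of $X$.

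Now $\lambda$ is a local equation of the reduced curve $A$, so some $\partial_j\lambda$ is not identically zero on $A$. It has at least $q$ zeros on the normalization of $A$, but at most $d(d-1)$ poles by Lemma 4.1. This is a contradiction. ∎

**Proposition 4.3.** *There is a vector $\psi_x(U)\in\mathcal O[U]^{r+1}$ with the following properties whenever $x$ is a generic point of $S$ or of $X$. Its entries are coprime, of maximum degree $d$. The cycle $C'_x$ is an integral curve, and $\psi_x:\mathbb P^1\to C'_x$ is birational, with inverse*
$$U=-\frac{\partial_1x\cdot y}{\partial_2x\cdot y}.\tag{3}$$

Thus $U$ is the slope of the line $H_y\cap T_xS$.

*Proof.* Let $\operatorname{Ch}(a,b,c)$ be the Chow form of $S'$, a form of degree $d$ in $a\wedge b\wedge c$. For a general constant vector $\zeta$ put
$$\Phi(U,W)=\operatorname{Ch}(x,\ \partial_1x+U\partial_2x,\ \zeta-W\partial_2x).$$
It has total degree at most $d$ in $(U,W)$. On a curve $A$ as in Lemma 4.1, its coefficient vector has polar divisor of degree at most $d(2d-1)\deg A$.

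Let $U$ be transcendental. If $S'\cdot H_x\cdot H_{\partial_1x+U\partial_2x}$ is a finite cycle $y_1+\dots+y_d$, then
$$\Phi\ \text{ is proportional to }\ \prod_i(\zeta\cdot y_i-W\,\partial_2x\cdot y_i)\tag{4}$$
as a polynomial in $W$.

*Step 1: $x=P$ is generic on $X$.* Differentiating $x\cdot Fx=0$ along $X$ gives $(\partial_1x+u\partial_2x)\cdot Fx=0$. By Lemma 4.2 it follows that $\partial_2x\cdot Fx\ne0$. By the dual of that lemma, $C'_P$ is integral, and it contains $FP$. So the cycle above is finite, and $\Phi\ne0$.

Put $\eta=(\zeta\cdot Fx)/(\partial_2x\cdot Fx)$. Then $\Phi(u,\eta)=0$. As $\zeta$ is general, $h(\eta)\ge h(Fx)=qn$.

Write $\Phi=\sum_{j\le e}a_j(U)W^j$, with $a_e\ne0$ and $\deg a_j\le d-j$. By (2),
$$h(u)>d(2d-1)n\ge h(\Phi).$$
So $a_e(u)\ne0$, and therefore $e\ge1$.

At any place put $\mu=\max(1,|u|)$. Then
$$|a_e(u)|\max(\mu,|\eta|)\le\|\Phi\|\,\mu^{d-e+1}.$$
This is clear if $|\eta|\le\mu$, and otherwise it follows from $\Phi(u,\eta)=0$. The product formula now gives
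$$qn\le d(2d-1)n+(d-e+1)h(u).$$
If $e\ge2$, then (2) and Lemma 3.1 yield
$$n/d\le1+d(2d-1)+(d-1)(d-2)+d^2/16<4d^2,$$
contrary to $q\ge4d^3$. Thus $e=1$.

*Step 2: $x$ is generic on $S$.* For $j\ge2$, the coefficient of $U^iW^j$ in $\Phi$ vanishes on $X$. On a general hyperplane section of $S$ it thus has $n$ zeros and at most $d^2(2d-1)<n$ poles. So it vanishes on $S$, and again $\deg_W\Phi=1$.

*Step 3.* In both cases, (4) shows that exactly one $y_i$, counted with multiplicity, has $\partial_2x\cdot y_i\neq0$. The others lie in the finite set $S'\cap H_x\cap H_{\partial_1x}\cap H_{\partial_2x}$, which does not depend on $U$.

The distinguished point is therefore rational over $\bar k(x)(U)$. Write it as $\psi_x(U)$, with coprime polynomial entries. It satisfies (3), so $\psi_x$ is birational onto a component of $C'_x$. Its degree is at most $d$, and equals $d$ for $x=P$.

For $x$ generic on $S$, scale $\psi_x$ to have coefficients in $\mathcal O$ and nonzero reduction. Under the specialization $x\to P$, points independent of $U$ specialize to points independent of $U$. So the point $\psi_x(U)$ specializes to $\psi_P(U)$. Hence $\psi_x$ has degree $d$, it parametrizes the whole cycle $C'_x$, and its reduction is a scalar multiple of $\psi_P$. ∎

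Dually, we obtain $\varphi_y(w)\in\mathcal O'[w]^{r+1}$ parametrizing $C_y$. Here $w$ is the slope of $H_{\varphi_y(w)}\cap T_yS'$.

**Lemma 4.4.** *After a constant Möbius change of $w$, the divisor $\varphi_y^*X$ is given by a monic polynomial $f_y\in\mathcal O'[w]$ of degree $n$, with the following properties.*

1. *If $y=FP$ is generic on $X'$, then $f_y=(w-w')^q(w-w'')$, where $w'\ne w''$ and $\varphi_y(w')=P$.*
2. *If $y$ is generic on $S'$, then $f_y$ has $n$ distinct roots, and $\varphi_y$ maps them bijectively onto $X\cap H_y$.*

*Proof.* In both cases $H_y$ meets $X$ only in generic points, where $S$ is smooth. So $\varphi^*X$ is a Cartier divisor on $\mathbb P^1_{\mathcal O'}$, and its fibres push forward to $H_y\cdot X$. Move $\infty$ away from its support. Part 1 follows from (1) and Lemma 4.2.

For part 2, let $P\in X\cap H_y$. Then $y\in C'_P$ is transcendental over $\bar k(P)$. By (3), the slope of $H_y\cap T_PS$ is transcendental over $\bar k(P)$, so it differs from $u(P)$. Thus $H_y\cdot X$ is reduced. ∎

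We make the dual Möbius change of $U$, and write $\tilde f_x(U)$ for the dual polynomial.

## 5. The shape of $f_y$

### Notation for §§5–6

Fix a generic point $x$ of $S$. Let $\Omega$ be an algebraic closure of $\bar k(x)$, and put
$$E=\Omega(U),\qquad y=\psi_x(U),\qquad f=f_y .$$
Since $C'_x$ has no constant point, $y$ is generic on $S'$. Comparing transcendence degrees, we get $x=\varphi_y(w_x)$ with $w_x$ transcendental over $\bar k(y)$, and
$$\bar k(x)(U)=\bar k(x,y)=\bar k(y)(w_x).\tag{5}$$

Put $\ell_j=\partial_jx\cdot y$ and $\rho_j=\frac{d}{dw}t_j(\varphi_y(w))\big|_{w=w_x}$. Both $(\ell_1,\ell_2)$ and $(\rho_1,\rho_2)$ are nonzero, because $C_y$ is reduced and $\varphi_y$ is birational. Since $\rho_1\ell_1+\rho_2\ell_2=0$, there is $\kappa\in E^*$ with
$$(\rho_1,\rho_2)=\kappa(\ell_2,-\ell_1).$$

Call the $n$ places of $E$ given by the roots of $\tilde f_x$ *special*. They are the places at which $y$ specializes to a point of $X'$. That point is necessarily generic, say $FP$. As $x\in C_{FP}$ is transcendental over $\bar k(P)$, so is the residue of $w_x$. It follows that $f(w_x)$ and $\kappa$ are units at special places.

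Let $w_1,\dots,w_n$ be the roots of $f$, and put
$$v_i=\frac1{w_i-w_x},\qquad \bar v=\sum_iv_i,\qquad V_i=\frac{v_i-\bar v}\kappa .$$
Let $\sigma_j\in E$ be the $j$-th elementary symmetric function of the $V_i$. Since $n=1$ in $k$, we have $\sigma_1=0$.

**Lemma 5.1.** *The function $\sigma_j$ is a polynomial in $U$ of degree at most $jd$.*

*Proof.* Fix a place of $E/\Omega$ and work in a complete algebraically closed extension. The entries of $y$ are polynomials of degree at most $d$, and $v_i-\bar v=\sum_j(v_i-v_j)$. So it suffices to prove
$$|v_i-v_j|\le|\kappa|\,\|y\|.$$
The right side is unchanged when $y$ is rescaled. Assume $\|y\|=1$ and, by symmetry, $|\ell_1|\le|\ell_2|$.

Expand $S$ at $x$ in the local coordinates $\tau_j=t_j-t_j(x)$. This gives a vector $x(\tau_1,\tau_2)$ of power series over the trivially valued field $\Omega$. For $|\tau_j|<1$ it converges to a point of $S$ that reduces to $x$, and hence lies in $S^\circ\setminus X$.

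Substitute $\tau_j=\ell_2s_j$. The equation $x(\tau)\cdot y=0$ becomes
$$(\ell_1/\ell_2)s_1+s_2+(\text{higher terms with integral coefficients})=0 .$$
Its solution $s_2$ is a power series in $s=s_1$ with integral coefficients and no constant term.

We obtain an injective analytic map from the disc $|s|<1$ to $C_y\setminus X$, sending $0$ to $x$. Its image consists of smooth points, because $|\partial_2x(\tau)\cdot y|=|\ell_2|\neq0$ there. So it lifts through $\varphi_y$ to an analytic map $w(s)$ into $\mathbb P^1$.

The function $v(s)=1/(w(s)-w_x)$ has a single pole, at $s=0$, and omits every value $v_i$. Since $\ell_2s=\rho_1(w-w_x)+\cdots$, we have $v(s)=\kappa/s+b_0+\cdots$ for some $b_0$. Thus
$$s\,(v(s)-v_i)=\kappa+(b_0-v_i)s+\cdots$$
is analytic and has no zero on the open unit disc. Its Newton polygon gives $|b_0-v_i|\le|\kappa|$ for every $i$, and the inequality follows. ∎

Let $\varphi_y^{(q)}$ be obtained from $\varphi_y$ by raising its coefficients to the $q$-th power. Put
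$$\Theta(w,T)=\varphi_y(w)\cdot\varphi_y^{(q)}(T),$$
and write $\Theta_1,\Theta_2$ for its partial derivatives.

**Proposition 5.2.** *We have*
$$f=(w-\alpha)(w^q-\beta)-\gamma,\qquad \alpha,\beta,\gamma\in\mathcal O',\quad\gamma\ne0 .$$
*With $M(T)=\alpha+\gamma/(T-\beta)$, we have $\Theta(M(T),T)=0$ and $\Theta_2(M(T),T)\ne0$ in $\bar k(y)(T)$.*

*Proof.* By Lemma 4.4(1), at a special place $\prod_i(V-V_i)$ reduces to a polynomial of the form $(V-b_1)^q(V-b_2)$. So for $2\le j\le q-1$, the polynomial $\sigma_j$ has $n$ distinct zeros. By Lemma 5.1,
$$\sigma_j=0\qquad\text{for }1\le j\le J:=\lfloor q/d\rfloor .$$
Consequently, modulo $\epsilon^{J+1}$,
$$\frac{f(w_x+\epsilon)}{f(w_x)}=\prod_i(1-v_i\epsilon)=(1-\bar v\epsilon)^n\prod_i\Big(1-\frac{\kappa V_i\epsilon}{1-\bar v\epsilon}\Big)\equiv1-\bar v\epsilon .$$
Since $w_x$ is transcendental over the coefficients of $f$, the Hasse derivatives of $f$ of orders $2,\dots,J$ vanish identically.

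Let $q'$ be the least power of $p$ exceeding $J$, and put $b=q/q'$. Then $1\le b<d$. By Lucas's theorem, every exponent occurring in $f$ is $0$ or $1$ modulo $q'$. So
$$f=wA(w^{q'})-B(w^{q'}),\qquad \deg A=b,\quad\deg B\le b .$$
As $f$ is separable, $A$ and $B$ are coprime. Thus $R=B/A$ has degree $b$, and $w_i=R(w_i^{q'})$.

Let $P_i=\varphi_y(w_i)\in X$. Since $P_i\cdot FP_i=0$, we have $\Theta(w_i,w_i^q)=0$. The polynomial $A(T)^d\,\Theta(R(T),T^b)$ therefore has the $n$ distinct roots $w_i^{q'}$. Its degree is at most $2bd<n$. Hence
$$\Theta(R(T),T^b)=0 .$$

By Lemma 4.2, $H_{FP_i}\cap T_{P_i}S=T_{P_i}X$. By Lemma 4.4(2), $\varphi_y$ is transversal to $X$ at $w_i$. Therefore $\Theta_1(w_i,w_i^q)\ne0$, and $R(T)$ is a simple root of $\Theta(\,\cdot\,,T^b)$.

So $R(T)$ is both separable and purely inseparable over $\bar k(y)(T^b)$. Hence $R(T)=M(T^b)$ for a Möbius transformation $M$. This gives the stated form of $f$, together with $\Theta(M(T),T)=0$ and $\Theta_1(M(T),T)\ne0$. Differentiating the identity gives $\Theta_2(M(T),T)\ne0$. ∎

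By Lemma 4.4(1), the reductions modulo the maximal ideal of $\mathcal O'$ satisfy
$$\bar\gamma=0,\qquad\bar\beta=w'^{\,q},\qquad\bar\alpha^q\ne\bar\beta.\tag{6}$$

## 6. The Hermitian cover

We show that $E(w_1)$ is the Hermitian function field over $\Omega$.

Define $w^*$ by $w^{*q}=\beta+\gamma/(w_x-\alpha)$, so that $M(w^{*q})=w_x$. By Proposition 5.2 and the transcendence of $w_x$, the element $w^{*q}$ is a simple root of $x\cdot\varphi_y^{(q)}(T)$. Taking $q$-th roots, $w^*$ is a simple root of $F^{-1}x\cdot\varphi_y(w)\in E[w]$. Since also $w^{*q}\in E$, we conclude that $w^*\in E$.

Put $f_0=f(w_x)$, $v^*=1/(w^*-w_x)$ and $a=v^*-\bar v\in E$. Then $\bar v=-(w_x^q-\beta)/f_0$ and $v^{*q}=-(w_x-\alpha)/f_0$. Direct expansion gives
$$v^nf(w_x+1/v)/f_0=(v-\bar v)(v-v^*)^q-\gamma/f_0^2 .$$
Also $a^q=N(w_x)/f_0^q$, where
$$N(w)=(w^q-\beta)^q-(w-\alpha)f(w)^{q-1}\in\mathcal O'[w].$$
By (6), the reduction of $N$ is
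$$\bar N=(\bar\alpha^q-\bar\beta)(w^q-\bar\beta)^{q-1}\neq0.\tag{7}$$
In particular $a\ne0$. The elements $Z_i=(v_i-\bar v)/a$ are the roots of
$$Z(Z-1)^q=c,\qquad c=\frac{\gamma}{f_0^2a^n}\in E^*,\tag{8}$$
and
$$c^q=\gamma^q\,f(w_x)^{q(q-1)}\big/N(w_x)^n.\tag{9}$$

Comparing coefficients gives $(a/\kappa)^q=\pm\sigma_q$ and $c=\pm\sigma_n/(a/\kappa)^n$. By Lemma 5.1, $a/\kappa$ is a polynomial of degree at most $d$, and
$$\deg c\le dn.\tag{10}$$
The next three lemmas determine the divisor of $c$.

**Lemma 6.1.** *The function $c$ has a simple zero at every special place.*

*Proof.* Let the place be $U=U_0$, with $\psi_x(U_0)=FP$. A dot denotes $d/dU$.

By the dual of Lemma 4.4(2), $\psi_x$ is transversal to $X'$ at $U_0$, with tangent line $H_x\cap T_{FP}S'$. Up to a constant Möbius change, the slope of this line is the residue of $w_x$. It is therefore transcendental over $\bar k(P)$.

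By the dual of Lemma 4.2, $H_P\cap T_{FP}S'$ is also a line, and it is defined over $\bar k(P)$. So the two lines differ, which means that
$$P\cdot\dot\psi_x(U_0)\ne0.\tag{11}$$

By (6), $w^*$ reduces to $w'$. So the arc $\Gamma(U)=\varphi_y(w^*)$ on $S$ passes through $P$ at $U_0$. Differentiating $\Gamma(U)\cdot\psi_x(U)=0$ and using (11) gives $\dot\Gamma(U_0)\cdot FP\ne0$.

Since $T_PX\subset H_{FP}$, the arc is transversal to $X$. Hence
$$f(w^*)=\gamma\,(w^*-w_x)/(w_x-\alpha)$$
has a simple zero at $U_0$, and so does $\gamma$. As $f(w_x)$ and $N(w_x)$ are units there, (9) finishes the proof. ∎

**Lemma 6.2.** *The function $c$ has no other zero.*

*Proof.* Let $\nu$ be a zero of order $m$, and let $y_0\in C'_x(\Omega)$ be the specialization of $y$ at $\nu$.

Exactly $q$ of the elements $T_i=Z_i-1$ have order $m/q$. For two of them, (8) gives
$$(1+T_i)(T_i-T_j)^{q-1}=-T_j^q .$$
So $T_i-T_j$ has order $m/(q-1)$.

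Let $e_i$ be the degree of $T_i$ over the completion $E_\nu$. The value group of $E_\nu(T_i,T_j)$ contains $m/(q-1)-m/q$. By (10),
$$e_ie_j\ge\frac{q(q-1)}m\ge\frac{q(q-1)}{dn}>d^2 .$$
Hence all but at most two of the $n$ roots have degree greater than $d$ over $E_\nu$.

Conjugate roots give points $P_i=\varphi_y(w_i)$ with the same specialization. Therefore $H_{y_0}\cdot X=D_1+D_2$, with $D_1,D_2$ effective, where $\deg D_2\le2$ and every point of $D_1$ has multiplicity greater than $d$.

Suppose that all points of $D_1$ are constant. The hyperplanes containing $D_1$ then form a linear system defined over $\bar k$. It has positive dimension, since $y_0\in H_x$ is not constant. So $D_2$ moves in a pencil, which is impossible because $X$ is not hyperelliptic.

Thus $D_1$ contains a generic point $P$. The subscheme $(d+1)P$ of $X$ lies on both $H_{y_0}$ and $C_{FP}$. By Lemma 4.2 and Bézout's theorem, $C_{FP}\subset H_{y_0}$. Hence $H_{y_0}\cdot X=qP+F^2P$. So $y_0=FP$, and $\nu$ is special. ∎

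**Lemma 6.3.** *The function $c$ has a single pole, of order $n$.*

*Proof.* By the last two lemmas, $\deg c=n$. So it suffices to find a pole of order divisible by $n$.

Extend the valuation of $\mathcal O'$ to an algebraic closure of $\bar k(y)$. By (7), $N$ has a root $w_0$ that reduces to $w'$. Since $\gamma\ne0$, the polynomials $N$ and $f$ are coprime. So $\varphi_y(w_0)$ does not lie on $X$, but it specializes to a generic point of $X$. It is therefore a generic point of $S$.

Consider the place $w_x\mapsto w_0$ of $\bar k(y)(w_x)$ over $\bar k(y)$. It sends $x$ to the generic point $\varphi_y(w_0)$, so it is trivial on $\bar k(x)$. By (5), it extends to a place $\nu$ of $E/\Omega$. By (9), $q\operatorname{ord}_\nu c$ is a negative multiple of $n$. Finally, $\gcd(q,n)=1$. ∎

**Proposition 6.4.** *There is a separable morphism $\pi:\mathcal H_\Omega\to X_\Omega$ of degree at most $d$.*

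*Proof.* By the dual of Proposition 5.2, the zeros of $c$ are those of a binary form $\sum a_{ij}U_iU_j^q$ with invertible matrix. Möbius transformations preserve this shape. In a coordinate $\tilde U$ for which the pole of $c$ is at infinity, (8) becomes
$$Z(Z-1)^q=\lambda\big((\tilde U-\alpha')(\tilde U^q-\beta')-\gamma'\big),$$
with $\lambda,\alpha',\beta',\gamma'\in\Omega$ and $\lambda\gamma'\ne0$.

The homogenization of this equation has the shape $\sum a_{ij}X_iX_j^q$, with determinant $\pm\lambda^2\gamma'\ne0$. By (F4) it defines a curve isomorphic to $\mathcal H_\Omega$. In particular, $f$ is irreducible over $E$, and $E(w_1)\cong\Omega(\mathcal H)$.

By Lemma 4.4(2), $E(w_1)=\Omega(P_1,U)$. Since this field is not $E$, the point $P_1$ is not defined over $\Omega$. So $\Omega(P_1)\cong\Omega(X)$.

Now $U$ is a root of $P_1\cdot\psi_x(T)\in\Omega(P_1)[T]$, which has degree at most $d$. At a special place, some conjugate $P_i$ of $P_1$ specializes to the point $P$ of (11). Hence $P_1\cdot\dot\psi_x(U)\ne0$, and the root is simple. ∎

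## 7. The cover is defined over $k$ and is Galois

**Lemma 7.1.** *The morphism $\pi$ is defined over $k$.*

*Proof.* Let $\pi'=F^2\circ\pi\circ F^{-2}$ be the conjugate of $\pi$ under the automorphism $F^2$ of $\Omega$. By (F1), $F^2$ acts as $-q$ on the $\Omega$-points of both Jacobians. So $\pi$ and $\pi'$ induce the same map of Jacobians, and
$$\pi'(P)+\pi(Q)\sim\pi(P)+\pi'(Q)\qquad(P,Q\in\mathcal H(\Omega)).$$
Since $X$ is not hyperelliptic, these divisors are equal. Choosing $Q$ with $\pi(Q)\ne\pi(P)$ gives $\pi'(P)=\pi(P)$. So $\pi$ is defined over the fixed field of $F^2$, which is $k$. ∎

Let $\pi:\mathcal H\to X$ be any separable $k$-morphism of degree $m$, with different $\mathfrak D$. A maximal curve of genus $g$ has $n^2+q(2g-2)$ rational points. The Hurwitz formula therefore gives
$$0\le m\,\#X(k)-\#\mathcal H(k)=(m-1)n^2-q\deg\mathfrak D.\tag{12}$$

**Lemma 7.2.** *If $m\ge3$ and $q\ge12m^2$, then $\pi$ is Galois.*

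*Proof.* By (12), at most $(m-1)n^2$ rational points of $X$ fail to split completely. So at least $q^3+1-(m-1)^2n^2$ rational points of $\mathcal H$ lie in completely split fibres.

Let $Y$ be the normalization of a $k$-irreducible component of $\mathcal H\times_X\mathcal H$. It has the same degree $e$ over both factors. Above each of the points just counted, $Y$ has $e$ rational points. So $Y$ is geometrically irreducible, and
$$\#Y(k)-q^2-1\ge e(q^3-m^2q^2)\ge\tfrac{11}{12}\,eq^3 .$$

The different of the first projection is at most the pullback of $\mathfrak D$ by the second. By (12), $\deg\mathfrak D\le(m-1)(q+3)$. Hence
$$2g_Y\le e(q^2-q+\deg\mathfrak D)\le e(q^2+mq)\le\tfrac{37}{36}\,eq^2 .$$

As in Ihara's argument, apply the Cauchy–Schwarz inequality to the real parts of the Frobenius eigenvalues of $Y$. This gives
$$1\le\#Y(\mathbb F_{q^4})\le q^4+1+2g_Yq^2-\frac{(\#Y(k)-q^2-1)^2}{g_Y}.$$
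Combining the three estimates,
$$\big(\tfrac{11}{12}\big)^2e\le\tfrac{37}{72}\big(1+\tfrac{37}{36}e\big),$$
which forces $e=1$. So every component of $\mathcal H\times_X\mathcal H$ is the graph of an automorphism, and $\pi$ is Galois. ∎

**Proof of Theorem B.** Proposition 6.4 and Lemma 7.1 give a separable $k$-morphism $\mathcal H\to X$ of degree $m\le d$. If $m\le2$, it is Galois. If $m\ge3$, then $q\ge4m^3\ge12m^2$, and Lemma 7.2 applies. ∎

By §3, this also proves Theorem A.

## 8. The corollaries

**Proof of Corollary C.** Let $g>n^2/8+1$. We first show that $X$ lies on a surface of degree at most $3$.

Castelnuovo's bound, as stated in [FGT, §1], gives $g\le q^2/8$ if $\dim|L|\ge5$. So $r\le\dim|L|\le4$.

- If $r=4$, the embedding is given by $|L|$. By [T, Theorem 1.1], a maximal curve with $\dim|L|=4$ and $g>\lfloor(q^2-2q+5)/8\rfloor$ lies on a surface of degree $3$.
- If $r=3$, we use Halphen's bound, which holds in every characteristic [MS, Theorem 1.1]. It says that an integral space curve of degree $n>12$ lying on no cubic has genus at most $n^2/8+1$. This step follows [BMN].

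Since $q\ge4\cdot3^3$ and $g\ge9n$, Theorem B gives $X\cong\mathcal H/G$ with $|G|\le3$.

The quotients of prime degree are classified in [CKT]. We recall why the genus determines the curve. For $|G|=2$ the genus is $\lfloor(q-1)^2/4\rfloor$, and the curve is unique by [FGT, AT, KT2].

For $|G|=3$, elements of $\mathrm{GU}_3(q)$ with the same Jordan form are conjugate, and their eigenvalues are stable under $\mu\mapsto\mu^{-q}$. Up to scalars and inversion, a generator of $G$ is thus one of the following. Here $\omega$ is a primitive cube root of unity.

| $q\bmod3$ | generator | $\deg\mathfrak D$ |
|---|---|---|
| $0$ | unipotent, one Jordan block | $4$ |
| $0$ | transvection | $2(q+2)$ |
| $1$ | eigenvalues $1,\omega,\omega^2$ | $4$ |
| $2$ | eigenvalues $1,\omega,\omega^2$ | $0$ |
| $2$ | eigenvalues the cube roots of a fixed non-cube in $\mu_{q+1}$ | $6$ |
| $2$ | eigenvalues $1,1,\omega$ | $2(q+1)$ |

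All these cases occur, and $g=(q^2-q+4-\deg\mathfrak D)/6$. This gives the stated genera, each from a single conjugacy class of subgroups. ∎

**Proof of Corollary D.** Suppose $g/q^2$ tends to a positive limit. For large $q$, Theorem A gives $X\cong\mathcal H/G$. The Hurwitz formula and (12) give
$$\Big|\,2g-\frac{q^2}{|G|}\,\Big|\le q+1 .$$
So the limit has the form $1/(2m)$.

Conversely, take primes $q\equiv-1\pmod m$. The maximal curves $y^q+y=x^{(q+1)/m}$ realize the limit $1/(2m)$, and the projective line realizes $0$. ∎

## References

[AT] M. Abdón, F. Torres, *On maximal curves in characteristic two*, Manuscripta Math. 99 (1999).

[BMN] P. Beelen, M. Montanucci, J. Niemann, *Uniqueness of the maximal function field with the third largest genus in characteristic 3*, arXiv:2610.35241.

[CKT] A. Cossidente, G. Korchmáros, F. Torres, *Curves of large genus covered by the Hermitian curve*, Comm. Algebra 28 (2000); see also arXiv:math/9807166.

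[FGT] R. Fuhrmann, A. Garcia, F. Torres, *On maximal curves*, J. Number Theory 67 (1997); arXiv:alg-geom/9610023.

[FT] R. Fuhrmann, F. Torres, *The genus of curves over finite fields with many rational points*, Manuscripta Math. 89 (1996).

[GK] M. Giulietti, G. Korchmáros, *A new family of maximal curves over a finite field*, Math. Ann. 343 (2009).

[I] Y. Ihara, *Some remarks on the number of rational points of algebraic curves over finite fields*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[K] M. Kneser, *Abschätzung der asymptotischen Dichte von Summenmengen*, Math. Z. 58 (1953).

[KT1] G. Korchmáros, F. Torres, *Embedding of a maximal curve in a Hermitian variety*, Compositio Math. 128 (2001); arXiv:math/9911043. In (F2), "Theorem 3.2" is the embedding theorem of §3, which is the second theorem of the abstract.

[KT2] G. Korchmáros, F. Torres, *On the genus of a maximal curve*, Math. Ann. 323 (2002).

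[M] S. Mori, *Projective manifolds with ample tangent bundles*, Ann. of Math. 110 (1979).

[MS] E. Macrì, B. Schmidt, *Derived categories and the genus of space curves*, Algebr. Geom. 7 (2020).

[MW] L. Ma, Y. Wang, *Explicit plane models for all Galois quotients of the Hermitian curve*, arXiv:2611.14073.

[RS] H.-G. Rück, H. Stichtenoth, *A characterization of Hermitian function fields over finite fields*, J. Reine Angew. Math. 457 (1994).

[St] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. Amer. Math. Soc. 80 (1968).

[T] S. Tafazolian, *A proof of the Korchmáros–Torres conjecture on the genus of maximal curves*, arXiv:2612.02651.
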